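\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\bbR}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Evaporation of solitary waves in expulsive potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the fate of solutions of the focusing, mass-subcritical nonlinear Schr\"odinger equation in a potential that is expulsive at infinity in at least one direction. The potential is a quadratic form with a negative eigenvalue, plus a time-dependent trap of any depth. We prove that {\it every} solution with finite energy and variance scatters, in every dimension. If the potential varies on the scale $1/h$, then nothing localized is left after time $e^{C/h}$. For the cubic equation on the line with potential $-h^2x^2$ we find the exact exponent. A soliton of frequency $\mu$ follows Newton's law until time $\exp((\pi\mu/2-\epsilon)/h)$, and every solution with smooth localized data of the same mass has dispersed by time $\exp((\pi\mu/2+\epsilon)/h)$. This proves the quantum evaporation of solitons predicted by Carr and Castin.
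\end{abstract}

\section{Introduction}

\subsection{Heuristics and earlier results}

A solitary wave of the nonlinear Schr\"odinger equation, placed in a potential $V(t,hx)$ with $h\ll1$, moves for a while like a classical particle. This was proved for times of order $1/h$ in \cite{BJ,FTY,FGJS}. Abou Salem \cite{AS} reached times of order $|\log h|/h$ and allowed the potential to depend on time. Holmer and Zworski \cite{HZ} sharpened the error for the cubic equation on the line. Longer times have been treated near a minimum of the potential and for weak potentials \cite{JFGS,GS,BM}. In this theory the corrections to Newton's law are ascribed to radiation, which raises two questions. How long does the particle live, and what is left when it is gone?

We answer these questions for expulsive potentials. Consider a soliton of frequency $\mu$ in the potential $-h^2x^2$. Its tail solves a linear equation at energy $-\mu$, and is no longer classically forbidden once $|x|>\sqrt\mu/h$. Mass should therefore tunnel out at the rate
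\begin{equation}\label{gamow}
\exp\Big(-2\int_0^{\sqrt\mu/h}\sqrt{\mu-h^2x^2}\,dx\Big)=e^{-\pi\mu/(2h)} .
\end{equation}
Matter-wave solitons were produced in an expulsive potential in \cite{Kh}. On the basis of WKB and numerical calculations, Carr and Castin \cite{CC} predicted that they evaporate in this way and finally explode.

There are two obstacles to a proof. The effect is smaller than every power of $h$, so modulation theory does not see it. Also, the solution does not remain close to a fixed soliton, so one must exclude every structure that could fail to radiate, and such structures have not been classified.

We show that all solutions evaporate, for all mass-subcritical powers and in all dimensions. One expulsive direction suffices, and no time-dependent trap in our class can prevent it. For the cubic equation on the line we show that (\ref{gamow}) gives the exact exponent of the lifetime.

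The closest rigorous results are of two kinds. Carles proved scattering in the isotropic inverted oscillator for defocusing nonlinearities \cite{Ca1}, and in saddle potentials when the expulsive force is sufficiently strong \cite{Ca2}. For focusing nonlinearities and a weak force, which is the regime of solitons, asymptotic completeness was open as far as we know. Secondly, for the mass-critical power, the isotropic inverted oscillator is the equation without potential written in self-similar variables. There the same tunneling produces the log-log law of Merle and Rapha\"el \cite{MR}. Kwak and Kwon \cite{KK} recently excluded self-similar blow-up at arbitrary mass, and proved the log-log bound for radial solutions. That change of variables does not reduce the equations studied here to an autonomous equation without potential.

Our main tool is a virial identity with an exponential weight, used as a Carleman estimate. Convexity of weighted norms has been used for unique continuation in \cite{EKPV}, and weights that flatten at infinity give lower bounds on linear tunneling in \cite{Bu,Da}. Such an estimate absorbs the nonlinearity only where the solution is already known to be small. We overcome this by moving the weight in from infinity one unit at a time, so that each application supplies the smallness needed for the next.

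\subsection{Notation}

We write $\|\cdot\|$ for the norm of $L^2(\bbR^N)$, $\langle x\rangle=(1+|x|^2)^{1/2}$, and
\[
\Sigma=\{f:\ \|f\|_\Sigma:=\|f\|_{H^1}+\|xf\|<\infty\}.
\]
Throughout, $L=1/h$. For a solution $\psi$ we set
\[
\rho=|\psi|^2,\qquad J=\Im(\overline\psi\,\partial_1\psi),\qquad m_j(t)=\int_{j\le x_1\le j+1}\rho(t,x)\,dx\quad(j\in\mathbb Z),
\]
\[
u=e^{-ihx_1^2/2}\psi,\qquad D=\partial_1-ihx_1,\qquad d(t)=\|D\psi(t)\|=\|\partial_1u(t)\| .
\]
A prime on a weight denotes its space derivative. We fix a smooth even function $\zeta$, nonincreasing on $[0,\infty)$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

\subsection{Description of the problem}

We study
\begin{equation}\label{NLS}
i\partial_t\psi=(-\Delta+V(t,hx))\psi-|\psi|^s\psi,\qquad \psi(0)=\psi_0\in\Sigma,\qquad 0<s<\frac4N .
\end{equation}
The basic example is the one-dimensional Gross--Pitaevskii equation
\begin{equation}\label{GP}
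i\partial_t\psi=-\partial_x^2\psi-h^2x^2\psi-|\psi|^2\psi .
\end{equation}
For $h=0$ it has the solitons $e^{i\mu t}\eta_\mu$, where $\eta_\mu=\sqrt{2\mu}\operatorname{sech}(\sqrt\mu x)$ and $\|\eta_\mu\|^2=4\sqrt\mu$. We first state our result for this example. The general result is Theorem \ref{main}.

\begin{theorem}\label{sharp}
Let $\mu,\epsilon>0$, and let $\psi$ solve (\ref{GP}).
\begin{itemize}
\item[(i)] Let $\psi_0=e^{iv_0x/2}\eta_\mu(x-X_0)$, and let $X$ solve Newton's equation $\ddot X=4h^2X$ with $X(0)=X_0$, $\dot X(0)=v_0$. There is $C$ such that, for small $h$,
\[
\inf_{\varphi\in\bbR}\big\|\psi(t)-e^{i\varphi+i\dot X(t)x/2}\eta_\mu(x-X(t))\big\|\le Ch^2
\quad\text{for }\ 0\le t\le e^{(\pi\mu/2-\epsilon)/h}.
\]
\item[(ii)] Let $\psi_0$ be any Schwartz function with $\|\psi_0\|\le\|\eta_\mu\|$. There is $c>0$ such that, for small $h$,
\[
\|\psi(t)\|_{L^\infty}\le e^{-c/h}\quad\text{for }\ t\ge e^{(\pi\mu/2+\epsilon)/h}.
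\]
\end{itemize}
\end{theorem}

Thus the soliton keeps its shape until the time suggested by (\ref{gamow}) and then disappears entirely. To exponential accuracy, nothing of the same mass outlives it.

Section \ref{sec:main} states the general result. Section \ref{sec:basic} collects the properties of the equation that we need. We prove Theorem \ref{main} in Section \ref{sec:proof} and Theorem \ref{sharp} in Section \ref{sec:GP}. The Appendix contains a Liouville theorem, which is needed only for Theorem \ref{sharp}(ii).

\section{Main result}\label{sec:main}

\subsection{The model}

Fix $K\ge1$. We take $V(t,x)=Q(x)+W(t,x)$ and assume the following.

\begin{itemize}
\item[(A1)] {\it Expulsive direction.} $Q(x)=\sum_{j=1}^N\omega_jx_j^2$, where $\omega_1=-1$ and $\omega_j\in[-K,K]$.
\item[(A2)] {\it Trap.} $W\in C^1(\bbR\times\bbR^N)$ is real, all its $x$-derivatives exist and are bounded, and for some $\alpha>0$
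\[
\langle x\rangle^\alpha|W|+\langle x\rangle|\nabla W|+|\partial_tW|\le K .
\]
\item[(A3)] {\it Data.} $\|\psi_0\|_\Sigma\le K$ and $0<h\le K$.
\end{itemize}

We write $H=-\Delta+h^2Q$ and $W_h(t,x)=W(t,hx)$.

\begin{remark}
Since $K$ is arbitrary, nothing is assumed small. Any quadratic form with a negative eigenvalue satisfies (A1) after a rotation and a change of $h$. The other directions may be confining, free or expulsive. There are no symmetry or spectral assumptions.
\end{remark}

\subsection{Statement of the main result}

\begin{theorem}\label{main}
Let $N\ge1$ and $0<s<4/N$, assume (A1)--(A3), and let $\psi$ solve (\ref{NLS}).
\begin{itemize}
\item[(i)] There are $C,c>0$, depending only on $N,s,K$, such that
\[
\sup_{y\in\bbR}\int_{|x_1-y|\le t^c}|\psi(t,x)|^2\,dx\le t^{-c}\qquad\text{for all }t\ge e^{C/h}.
\]
\item[(ii)] There is $\psi_+\in L^2$ such that $\|\psi(t)-e^{-itH}\psi_+\|\to0$ as $t\to+\infty$.
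\end{itemize}
\end{theorem}

\begin{remark}
By Theorem \ref{sharp}(i), the form $e^{C/h}$ of the waiting time is optimal. Both conclusions fail for $V=0$, where solitary waves exist.
\end{remark}

\begin{remark}
On any ball, $V$ can be the periodically modulated harmonic trap of \cite[Section 6]{AS}. Whether or not the motion of the center is Mathieu unstable, such a trap on an expulsive background has lost essentially all its mass by time $e^{C/h}$.
\end{remark}

\section{Well-posedness and properties of the equation}\label{sec:basic}

We will rescale and translate solutions, so we consider the more general equation
\begin{equation}\label{gen}
i\partial_t\psi=(H+U(t,x))\psi-\lambda|\psi|^s\psi,\qquad 0\le\lambda\le1,\quad |U|\le K,\quad\|\psi\|\le K .
\end{equation}
Here $U$ is real, with bounded $x$-derivatives. Put $p=s+2$. In this section, constants depend only on $N,s,K$.

By \cite[Section 1]{Ca3}, data in $\Sigma$ give a unique global solution with
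\[
\psi,\ \nabla\psi,\ x\psi\in C(\bbR,L^2)\cap L^{4p/(Ns)}_{loc}(\bbR,L^p),
\]
and $\|\psi(t)\|$ is conserved. In this class the energy and virial identities are justified by the usual regularization \cite{Caz}.

\subsection{Identities and symmetries}

For weights $\Xi(t,x_1)$ and $a(x_1)$ we have the continuity and virial identities
\begin{align}
\frac d{dt}\int\Xi\rho&=\int\partial_t\Xi\,\rho+2\Xi'J=\int(\partial_t\Xi+2hx_1\Xi')\rho+2\Xi'\Im(\overline\psi D\psi),\label{cont}\\
\frac d{dt}\int2a'J&=\int4a''|\partial_1\psi|^2-a''''\rho+(4h^2x_1-2\partial_1U)a'\rho-\frac{2s\lambda}{p}a''|\psi|^p .\label{vir}
\end{align}
For a real weight $\beta(x_1)$, integration by parts gives
\begin{equation}\label{hardy}
\int4\beta^2|\partial_1\psi|^2-(\beta^2)''\rho=\int4|\partial_1(\beta\psi)|^2+2(\beta\beta''-\beta'^2)\rho .
\end{equation}
Where $b=\beta^2$ is positive, $2(\beta\beta''-\beta'^2)=b(\log b)''$.

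Taking $\Xi=\zeta((e^{-2h(t-t_1)}x_1-y)/w)$ in (\ref{cont}), we obtain for $t\ge t_1$ and $w>0$
\begin{equation}\label{noreturn}
\int_{|x_1-e^{2h(t-t_1)}y|\le w}\rho(t)\le\int_{|x_1-y|\le2w}\rho(t_1)+\frac Cw\int_{t_1}^te^{-2h(t'-t_1)}d(t')\,dt' .
\end{equation}

If $\ddot X=4h^2X$, then for a suitable real function $\varphi(t)$,
\begin{equation}\label{sym}
e^{i\varphi(t)+i\dot X(t)x_1/2}\,\psi(t,x-X(t)e_1)
\end{equation}
solves (\ref{gen}) with $U$ translated. When $\dot X=2hX$, this transformation translates $u$, so it preserves $d(t)$ and the Sobolev norms of $u$. With such an $X$ we can move any value of $x_1$ to the origin at a given time.

\subsection{A priori bounds}

\begin{lemma}\label{str}
There is $\theta>0$ with the following property. Let $\psi$ solve (\ref{gen}), and let $I$ be a time interval with $1\le|I|\le2$. Then $\int_I\int|\psi|^p\le C$. Moreover, if $\chi(t,x_1)$ is smooth and compactly supported in $x_1$, with $|\chi|\le1$, then
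\begin{equation}\label{locstr}
\int_I\!\int|\chi\psi|^p\le C\sup_{I}\|\chi\psi\|^{2\theta}\int_I\big(\|\chi\psi\|^2+\|G_\chi\|^2\big)dt,
\end{equation}
where
\[
G_\chi=(i\partial_t\chi+\chi'')\psi+2\chi'\partial_1\psi=i(\partial_t\chi+2hx_1\chi')\psi+\chi''\psi+2\chi'D\psi .
\]
\end{lemma}

\begin{proof}
By Mehler's formula, $\|e^{-itH}\|_{L^1\to L^\infty}\le C|t|^{-N/2}$ for $|t|\le c$. The Strichartz estimates \cite{KT} therefore hold on $I$ with uniform constants. Let $p_*=2+4/N$, and write $\|\cdot\|_r$ for the norm of $L^r(I\times\bbR^N)$.

For every $\delta>0$ we have $|\psi|^s\le C_\delta+\delta|\psi|^{4/N}$. The usual continuity argument on short intervals, together with conservation of mass, gives $\|\psi\|_{p_*}\le C$. Since $2<p<p_*$, the first claim follows.

The function $f=\chi\psi$ solves $i\partial_tf=Hf+(U-\lambda|\psi|^s)f+G_\chi$. The potential $U-\lambda|\psi|^s$ is bounded in $L^\infty+L^{(N+2)/2}$ on $I\times\bbR^N$. Split $I$ into a bounded number of intervals on which its contribution can be absorbed, and start from a time at which $\|f(t)\|$ is smallest. This gives $\|f\|_{p_*}\le C(\|f\|_2+\|G_\chi\|_2)$, and hence the same bound for $\|f\|_p$. By interpolation with $\|f\|_{p_*}\le C$, we also have $\|f\|_p^s\le C\|f\|_2^{2\theta}$ for some $\theta>0$. Multiplying the bounds for $\|f\|_p^2$ and $\|f\|_p^s$ gives (\ref{locstr}).
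\end{proof}

\begin{lemma}\label{energy}
Under (A1)--(A3), the solution of (\ref{NLS}) satisfies
\[
d(t)^2+h\int_0^td(t')^2dt'\le C(1+t),\qquad t\ge0 .
\]
\end{lemma}

\begin{proof}
Let $\nu_j=\max(-\omega_j,0)^{1/2}$, $S=\frac h2\sum\nu_jx_j^2$, $Q_+=\sum\max(\omega_j,0)x_j^2$ and $f=e^{-iS}\psi$. Then
\[
i\partial_tf=(-\Delta+h^2Q_++W_h-|f|^s)f-i(2\nabla S\cdot\nabla+\Delta S)f .
\]
Since $\nabla S\cdot\nabla Q_+=0$, the functional $\cE=\int|\nabla f|^2+(h^2Q_++W_h)\rho-\frac2p|f|^p$ satisfies
\[
\frac{d\cE}{dt}=-4h\sum_j\nu_j\|\partial_jf\|^2+\frac{2s}p\Delta S\int|f|^p+\int(\partial_tW_h+2\nabla S\cdot\nabla W_h)\rho .
\]
By Lemma \ref{str} and (A2), the last two terms have integral at most $C(1+t)$ over $[0,t]$. Since $s<4/N$, the Gagliardo--Nirenberg inequality gives $\cE\ge\frac12\|\nabla f\|^2-C$. Finally $\cE(0)\le C$, $\nu_1=1$ and $\|\partial_1f\|=d$.
\end{proof}

\section{Proof of the main result}\label{sec:proof}

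Mass that has travelled far in the expulsive direction hardly returns, and the total mass is finite. A long time interval therefore contains a window in which almost no mass crosses a distant pair of hyperplanes. We show that in such a window there is almost no mass near the origin either.

\subsection{The weight}

A {\it profile} is a function $\gamma\in C_c^\infty([0,\infty))$ such that
\begin{equation}\label{profile}
\gamma\ge0,\qquad \gamma(y)\gamma'(y)+4y>0\quad\text{for all }y\ge0 .
\end{equation}
In particular $\gamma(0)>0$ and $\gamma'(0)>0$. We set $\Gamma(y)=\int_0^y\gamma$ and $\Gamma_\infty=\int_0^\infty\gamma$.

\begin{lemma}\label{prof}
For all $r,\epsilon>0$ there is a profile with $\gamma(0)=2r$ and $|\Gamma_\infty-\pi r^2/2|<\epsilon$, such that $\{\gamma>0\}=[0,y_1)$ with $y_1<r+\epsilon$.
\end{lemma}

\begin{proof}
For small $\delta>0$ choose $\Theta\ge0$ with $\sqrt\Theta$ smooth, $0\le\Theta'\le1$, $\{\Theta>0\}=(-\delta,\infty)$, and $\Theta(w)=w$ for $w\ge\delta$. Put $\gamma(y)=2\Theta(r^2+\delta y-y^2)^{1/2}$. Then $\gamma\gamma'+4y=2\delta\Theta'+4y(1-\Theta')>0$. As $\delta\to0$, $\gamma$ converges uniformly to $2(r^2-y^2)_+^{1/2}$.
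\end{proof}

Fix a profile. Let $\tau(z)=Lz/(L+z)$, which is concave and comparable to $\min(z,L)$. For a small constant $\nu>0$ and $z\ge1$ define
\[
B(t,z)=\frac{\exp\big(L\Gamma(hz)-\nu h|t|\big)}{z^{1/2}\,(\tau(z)+\nu|t|)^2},\qquad b=(1-\zeta(z))^2B,\qquad a(t,z)=\int_1^z(z-z')b(t,z')\,dz' .
\]
We set $a=b=0$ for $z\le1$, so that $a''=b$. At distance $z$ the weight is localized in time on the scale $\tau(z)$. This is what makes the constant in Proposition \ref{step} independent of $h$.

\begin{lemma}\label{weight}
There are $\nu,y_0,c_0>0$, depending only on $\gamma$, such that for small $h$
\begin{align}
b(\log b)''+h(4hz-c_0)a'-\partial_t^2a&\ge c_0\tau^{-2}b,&&z\ge2,\ t\ne0,\label{w1}\\
-\partial_ta(0+,z)&\ge c_0z^{-7/2}e^{\gamma(0)z},&&3\le z\le y_0L .\label{w2}
\end{align}
\end{lemma}

\begin{proof}
Write $y=hz$. Since $\tau$ is concave and $0\le\tau'/\tau\le1/z$,
\begin{equation}\label{w3}
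\gamma(y)-\frac5{2z}\le(\log B)'\le\gamma(y),\qquad(\log B)''\ge\frac1{2z^2}+h\gamma'(y),\qquad0\le\partial_t^2B\le\frac{11\nu^2}{\tau^2}B .
\end{equation}
Choose $y_0\in(0,1]$ such that $\gamma'\ge\gamma'(0)/2$ on $[0,y_0]$. The constants $C$ below do not depend on $\nu$.

\noindent{\it The region $y\le y_0$.} For $1\le z'\le z\le y_0L$, (\ref{w3}) gives
\begin{equation}\label{w4}
B(t,z')\le(1+z-z')^{5/2}e^{-\gamma(0)(z-z')}B(t,z).
\end{equation}
Hence $a'\le Cb$ and $\partial_t^2a\le C\nu^2z^{-2}b$ for $z\ge2$. This proves (\ref{w1}) when $\nu$ and $c_0$ are small. Also, $-\partial_tb(0+,z')\ge2\nu z'^{-7/2}e^{\gamma(0)z'}$ for $2\le z'\le y_0L$. Integrating over $z'\in[z-1,z]$ gives (\ref{w2}).

\noindent{\it The region $y\ge y_0$.} The upper bound on $(\log B)'$ gives
\[
\frac{a'}b\ge\int_0^{L^{1/3}}e^{-\gamma(y)w-Chw^2}dw\ge\frac{1-o(1)}{\gamma(y)+L^{-1/3}},
\]
that is,
\begin{equation}\label{w5}
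b\le(\gamma(y)+o(1))\,a'\qquad\text{uniformly as }h\to0 .
\end{equation}
Next,
\[
\partial_t^2a\le11\nu^2z\int_1^z\tau^{-2}b\le C\nu^2h^2z\,a'=C\nu^2hy\,a' .
\]
Here the part of the integral over $[1,y_0L]$ is at most $Ch^2b(t,y_0L)\le Ch^2a'(t,y_0L)$, by (\ref{w4}) and (\ref{w5}). With $\gamma'_-=\max(-\gamma',0)$, the left side of (\ref{w1}) is thus at least
\[
ha'\big(4y-(\gamma+o(1))\gamma'_--c_0-C\nu^2y\big).
\]
By (\ref{profile}), $4y-\gamma\gamma'_-\ge cy$ for $y\ge y_0$. For small $\nu,c_0,h$ we get the lower bound $cha'\ge c'hb$. This proves (\ref{w1}), because $\tau^{-2}\le Ch^2$ in this region.
\end{proof}

\subsection{The weighted virial estimate}

Fix $\kappa\in(0,\gamma(0))$. For a large radius $R$, we measure the solution near $|x_1|=R$ by
\[
\cR(t)=e^{\Gamma_\infty L}\int_{R/2\le|x_1|\le3R}\big(R^{3/2}\rho+R^{-1/2}|D\psi|^2\big)dx .
\]

\begin{proposition}\label{step}
There are $\epsilon_0,C_0,h_0>0$, depending only on $N,s,K,\gamma,\kappa$, with the following property. Let $h\le h_0$, let $L^2\le R\le e^{L^{3/2}}$, and let $k\in[-\epsilon_0L,R/2]$ be an integer. Let $\psi$ solve (\ref{gen}) on $I=[t_0-L^3,t_0+L^3]$, with
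\[
|\partial_1U|\le\epsilon_0h,\qquad d\le e^{L^{3/2}},\qquad\int_I\cR\le1 .
\]
Suppose that for all $t\in I$
\begin{equation}\label{small}
\lambda\,m_j(t)^\theta\le\epsilon_0\min(j-k+1,L)^{-2},\qquad k\le j\le2R .
\end{equation}
Then $m_j(t_0)\le C_0e^{-\kappa(j-k)}$ for $0\le j-k\le\epsilon_0L$.
\end{proposition}

\begin{proof}
We may take $t_0=0$ and $\epsilon_0\le\min(c_0/6,y_0/2)$. Let $z=x_1-k$ and $A=\zeta(x_1/R)a(t,z)$. By (\ref{cont}) and (\ref{vir}), for $t\neq0$ the derivative of $\int(2A'J-\partial_tA\,\rho)$ is
\[
\mathcal V(t)=\int4A''|\partial_1\psi|^2+\big((4h^2x_1-2\partial_1U)A'-A''''-\partial_t^2A\big)\rho-\frac{2s\lambda}pA''|\psi|^p .
\]
The weight is even in $t$, and $\partial_tA(0+)\le0$. The boundary terms at $t=\pm L^3$ are at most $e^{-\nu L^2+CL^{3/2}}$. Integrating on both sides of $t=0$ therefore gives
\begin{equation}\label{v1}
2\int|\partial_tA(0+)|\,\rho(0)+\int_I\mathcal V\,dt\le1 .
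\end{equation}
We apply (\ref{hardy}) with $\beta=\zeta(x_1/R)\sqrt b$. The difference $A''-\beta^2$ is supported in $R\le x_1\le2R$. Note also that $4h^2x_1-2\partial_1U\ge h(4hz-c_0)$. We divide $I$ into intervals of length between $1$ and $2$, and treat three regions.

\noindent{\it The near region.} On $1\le z\le2$ the coefficient of $\rho$ is at least $-C\langle t\rangle^{-2}$. On $z\le3$ we have $b\le C\langle t\rangle^{-2}$. By Lemma \ref{str}, the $\rho$-terms on $z\le2$ and the nonlinear term on $z\le3$ contribute at least $-C$ to $\int_I\mathcal V$.

\noindent{\it The far region.} On $R-3\le x_1\le2R$, the coefficients of $|\partial_1\psi|^2$ and $|\psi|^p$ are $O(e^{\Gamma_\infty L}R^{-1/2})$, and that of $\rho$ is $O(e^{\Gamma_\infty L}R^{3/2})$. We use (\ref{locstr}) on unit slabs, and $|\partial_1\psi|\le|D\psi|+h|x_1\psi|$. The linear terms on $x_1\ge R$ and the nonlinear term on $x_1\ge R-3$ then contribute at least $-C\int_I\cR\ge-C$.

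\noindent{\it The middle region.} On $k+2\le x_1\le R$ we have $|\beta'|\le C\beta$. By (\ref{w1}), the linear terms there contribute at least
\[
\iint4|\partial_1(\beta\psi)|^2+c_0\tau^{-2}b\rho\ \ge\ cY,\qquad Y:=\int_I\int_{k+2\le x_1\le R}\tau^{-2}b\,(\rho+|\partial_1\psi|^2).
\]
It remains to bound the nonlinear term on the slabs $[j,j+1]$ with $k+3\le j\le R-2$. On each time interval of the partition, apply (\ref{locstr}) with a cutoff equal to $1$ on $[j,j+1]$ and supported in $[j-1,j+2]$. On such a box, $b$ and $\tau$ vary by bounded factors. By (\ref{small}), the sum of these terms is at most $C\epsilon_0Y$, which is absorbed when $\epsilon_0$ is small.

Hence $\int_I\mathcal V\ge-C$. Now (\ref{v1}) and (\ref{w2}) give the claim for $j-k\ge3$. For $j-k\le2$ it follows from $m_j\le K^2$.
\end{proof}

\subsection{Iteration}

The conclusion of Proposition \ref{step} is stronger than hypothesis (\ref{small}), except on a bounded number of slabs. We can handle those slabs in either of two situations.

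\begin{itemize}
\item[(a)] $\lambda\le\lambda_0$, where $\lambda_0>0$ depends only on $N,s,K,\gamma,\kappa$.
\item[(b)] $\psi$ solves (\ref{GP}), $\|\psi\|^2\le M<2\kappa$, and $\sup_t\|u(t)\|_{H^l}\le K_l$ for every $l$, with $M$ and $K_l$ independent of $h$.
\end{itemize}

\begin{proposition}\label{iter}
Fix $0<\epsilon_1\le\kappa\epsilon_0/4$, and let $R_1=\lceil e^{\epsilon_1L}\rceil$, $R\ge R_1^3$ and $R^2\le T\le e^{L^{3/2}}$. Let $\psi$ solve (\ref{gen}) on $[0,T]$, and assume (a) or (b). Suppose that
\begin{equation}\label{hyp}
|\partial_1U|\le\epsilon_0h,\qquad d\le e^{L^{3/2}},\qquad\frac1T\int_0^Td^2\le L,
\end{equation}
and that
\begin{equation}\label{flux}
\frac1T\int_0^T\cR\le R_1^{-2}.
\end{equation}
Then, if $h$ is small in terms of the fixed constants,
\[
\int_{|x_1|\le R_1/2}\rho(T)\le R_1^{-1/2}.
\]
\end{proposition}

\begin{proof}
{\it Step 1. Choice of a window.} Taking $\Xi=\frac12\min(x_1^2,9R^2)$ in (\ref{cont}) gives
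\[
\frac d{dt}\int\Xi\rho\ge h\int_{|x_1|\le3R}x_1^2\rho-Ld^2 .
\]
Using only (\ref{hyp}) and $T\ge R^2$, we deduce
\begin{equation}\label{F}
\frac1T\int_0^TF\le CL^3,\qquad F(t):=d(t)^2+\int_{|x_1|\le3R}x_1^2\rho .
\end{equation}
By averaging over $t_*\in[T/4,3T/4]$, we find a window $I_*=\{|t-t_*|\le5R_1L^3\}\subset[0,T]$ such that
\begin{equation}\label{window}
\int_{I_*}\cR\le1,\qquad\int_{I_*}F\le CR_1L^6,\qquad\int_{t_*}^Te^{-2h(t-t_*)}d(t)\,dt\le CL^{3/2}.
\end{equation}
Let $R_1\le j\le2R$. Take $\Xi=\chi(x_1/j)$, where $\chi\ge0$ equals $1$ on $[1,5/4]$ and is supported in $[1/2,3/2]$. By (\ref{cont}), both $\int\Xi\rho$ and its time derivative are bounded in modulus by $Cj^{-2}F$. Hence
\begin{equation}\label{base}
m_j(t)\le CL^6R_1^{-1}\le R_1^{-1/2},\qquad t\in I_*,\quad R_1\le j\le2R .
\end{equation}

\noindent{\it Step 2. Induction.} Let $n=\lfloor\epsilon_0L\rfloor$ and $I_k=\{|t-t_*|\le2(k+n+1)L^3\}$. Note that $C_0e^{-\kappa n}\le R_1^{-3}$, and that $I_k\subset I_*$ for $k\le R_1$. Call $k$ {\it good} if (\ref{small}) holds on $I_k$. By (\ref{base}), $R_1$ is good. We show that every integer in $[-n,R_1]$ is good.

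Suppose that all integers in $[k,R_1]$ are good, where $k\ge-n$. Apply Proposition \ref{step} to each of them. For every $t$ within distance $L^3$ of $I_{k-1}$, we obtain
\begin{equation}\label{ind}
m_j(t)\le C_0e^{-\kappa\min(j-k,n)},\qquad k\le j\le R_1+n .
\end{equation}
Together with (\ref{base}) this gives, for the same $t$,
\begin{equation}\label{ind2}
m_j(t)\le C_0e^{-\kappa(j-k)}+R_1^{-1/2},\qquad k\le j\le2R .
\end{equation}
So there is a constant $j_0$, independent of $h$, $k$ and $\lambda$, such that the inequality required for $k-1$ to be good holds whenever $j\ge k+j_0$. It remains to check that
\begin{equation}\label{rest}
\lambda\,m_j(t)^\theta\le\epsilon_0(j_0+1)^{-2},\qquad k-1\le j<k+j_0,\quad t\in I_{k-1}.
\end{equation}
In case (a) this holds with $\lambda_0=\epsilon_0(j_0+1)^{-2}K^{-2\theta}$.

In case (b), suppose that (\ref{rest}) fails along a sequence $h\to0$, at $k=k_h$ and $t=t_h$. The functions $u_h(t,x)=u(t_h+t,k_he^{2ht}+x)$ are bounded in every $H^l$ and solve
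\[
i\partial_tu_h+\partial_x^2u_h+|u_h|^2u_h=-ih(2x\partial_x+1)u_h .
\]
A subsequence converges locally uniformly to a solution $u_\infty$ of the cubic equation without potential on $\bbR\times\bbR$. The limit is bounded in every $H^l$, has mass at most $M$, and satisfies $u_\infty(0)\neq0$. We may assume that $2hk_h\to v\in[-2\epsilon_0,\infty]$.

If $v=\infty$, then (\ref{ind2}) gives $u_\infty(t)=0$ for $t>0$, which is impossible by continuity. If $v<\infty$, it gives
\[
\int_x^{x+1}|u_\infty(t)|^2\le Ce^{-\kappa(x+vt)}\qquad\text{for }x+vt\ge0,\ t\in\bbR .
\]
After a Galilean transformation, Lemma \ref{liouville} shows that $u_\infty=0$, again a contradiction. This completes the induction.

\noindent{\it Step 3. Conclusion.} Use (\ref{ind}) with $k=-n$ and $t=t_*$, and repeat the argument with $x_1$ replaced by $-x_1$. We get $\int_{|x_1|\le R_1}\rho(t_*)\le R_1^{-1}$. The claim now follows from (\ref{noreturn}) with $y=0$ and $w=R_1/2$, and the last bound in (\ref{window}).
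\end{proof}

\subsection{Proof of Theorem \ref{main}}

\begin{proof}[Proof of (i)]
Fix any profile, and put $\kappa=\gamma(0)/2$, $\epsilon_1=\kappa\epsilon_0/4$ and $C_1=4\Gamma_\infty+12\epsilon_1$. For $0<\ell\le1$, the function $\ell^{N/2}\psi(\ell^2t,\ell x)$ solves (\ref{gen}) with $h$ replaced by $\tilde h=\ell^2h$, and with
\[
\lambda=\ell^{2-Ns/2},\qquad U=\ell^2W(\ell^2t,h\ell x),\qquad|\partial_1U|\le K\ell\tilde h .
\]
Let $\ell_0$ be a small constant depending only on $N,s,K$, and let $t\ge\exp(C_1/(\ell_0^2h))$. By continuity there is $\ell\le\ell_0$ such that
\[
T:=t/\ell^2=e^{C_1\tilde L},\qquad \tilde L=1/\tilde h .
\]
We apply Proposition \ref{iter} to the rescaled solution with $R=T^{1/2}$, after using (\ref{sym}) to move an arbitrary value of $x_1$ to the origin at time $T$.

For small $\ell_0$, the parameter $\tilde h$ is small and (a) holds, since $s<4/N$. By Lemma \ref{energy}, the rescaled $d^2$ is at most $CT$, and its average is at most $C\ell^2/h=C\ell^4\tilde L$. Thus (\ref{hyp}) holds. Since $\cR\le4e^{\Gamma_\infty\tilde L}R^{-1/2}F$, the bound (\ref{F}) shows that the average of $\cR$ is at most $C\tilde L^3e^{-3\epsilon_1\tilde L}$. This gives (\ref{flux}).

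In the original variables, every slab $|x_1-y|\le\ell R_1/2$ therefore carries mass at most $R_1^{-1/2}$ at time $t$. Since $\ell\ge(K\tilde L)^{-1/2}$, we have $\ell R_1/2\ge R_1^{1/2}$. Finally $R_1\ge t^{\epsilon_1/C_1}$, so (i) holds with $c=\epsilon_1/(2C_1)$.
\end{proof}

\begin{proof}[Proof of (ii)]
Here $h$ is fixed, and constants may depend on it. As in \cite{TY}, conservation of mass lets us prove strong convergence by testing against linear solutions.

By Lemma \ref{energy}, there is a sequence of times $t_1\to\infty$ with $d(t_1)\le C$. For such a $t_1$ and $t\ge t_1$, let
\[
\phi(t)=e^{-i(t-t_1)H}\psi(t_1),\qquad m_*(t)=\sup_y\int_{|x_1-y|\le1}|\phi(t)|^2 .
\]
The function $e^{2ht}D\phi$ solves the linear equation, so $\|D\phi(t)\|\le Ce^{-2h(t-t_1)}$. For each $x_1$, the integral of $|\phi|^2$ over the other variables is at most $2\|\phi\|\|D\phi\|$. We can also apply (\ref{noreturn}) to $\phi$ with $w=t_1^c/2$, and use (i) at time $t_1$. These two bounds give
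\begin{equation}\label{mstar}
m_*(t)\le C\min\big(e^{-2h(t-t_1)},\,t_1^{-c}\big).
\end{equation}
On $I=[t',t'+1]$ with $t'\ge t_1$, apply (\ref{locstr}) to $\phi$ with the cutoffs $\chi=\zeta(e^{-2h(t-t')}x_1-j)$. They satisfy $\partial_t\chi+2hx_1\chi'=0$, so summing over $j\in\mathbb Z$ gives
\[
\int_I\!\int|\phi|^p\le C\sup_Im_*^\theta .
\]
Moreover $\|W_h\phi\|^2\le C(rm_*+r^{-2\alpha})$ for all $r\ge1$. Hence $\|W_h\phi\|\le Cm_*^{\theta'}$ for some $\theta'>0$.

Now $\frac d{dt}\int\psi\overline\phi=-i\int(W_h-|\psi|^s)\psi\overline\phi$, and $\psi$ and $\phi$ have the same constant mass. By H\"older's inequality and Lemma \ref{str},
\[
\sup_{t\ge t_1}\|\psi(t)-\phi(t)\|^2\le C\sum_{n\ge0}\ \sup_{[t_1+n,\,t_1+n+1]}\big(m_*^{\theta'}+m_*^{\theta/p}\big).
\]
By (\ref{mstar}), the right side tends to $0$ as $t_1\to\infty$. So $e^{itH}\psi(t)$ is Cauchy in $L^2$.
\end{proof}

\section{The lifetime of a matter-wave soliton}\label{sec:GP}

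In this section we prove Theorem \ref{sharp}. Schwartz regularity persists for (\ref{GP}), see \cite{Ca3}, and
\begin{equation}\label{ueq}
\partial_tu=i(\partial_x^2u+|u|^2u)-h(2x\partial_x+1)u .
\end{equation}

\begin{lemma}\label{sob}
For fixed Schwartz data and $h\le1$, we have $\sup_{t\ge0}\|u(t)\|_{H^l}\le K_l$ for every $l$, with $K_l$ independent of $h$.
\end{lemma}

\begin{proof}
For each $l\ge1$, the cubic equation without potential conserves a functional $E_l=\|\partial_x^lu\|^2+\cdots$, see \cite{ZS,FT}. The remaining terms are integrals of monomials of degree $2m\ge4$ that contain $2l-2(m-1)$ derivatives. By the Gagliardo--Nirenberg inequality and conservation of mass, each is at most $C\|\partial_x^lu\|^{2-(m-1)/l}$ in modulus.

The last term in (\ref{ueq}) generates dilations. Its contribution to the derivative of $\|\partial_x^lu\|^2$ is $-4lh\|\partial_x^lu\|^2$. Its contribution to the derivative of any other term is a constant times $h$ times that term. Hence $\frac d{dt}E_l\le-hE_l+Ch$, while $E_l\ge\frac12\|\partial_x^lu\|^2-C$.
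\end{proof}

\subsection{The upper bound}

\begin{proof}[Proof of Theorem \ref{sharp}(ii)]
By Lemma \ref{prof}, we can choose a profile and $\kappa$ with
\[
2\sqrt\mu<\kappa<\gamma(0),\qquad\Gamma_\infty<\frac{\pi\mu}2+\frac\epsilon2 .
\]
Then $\|\psi\|^2\le4\sqrt\mu<2\kappa$, so (b) and (\ref{hyp}) hold by Lemma \ref{sob}. Let $\epsilon_1=\min(\kappa\epsilon_0/4,\epsilon/20)$, $R=R_1^3$ and $T=e^{(\pi\mu/2+\epsilon)L}$. We verify (\ref{flux}).

Let $\chi$ be an even cutoff equal to $1$ for $1/2\le|x|\le3$ and supported in $1/4\le|x|\le4$. Put $f=\chi(x/R)u$. Splitting frequencies at $R^{1/2}$ and using Lemma \ref{sob}, we get $\|\partial_xf\|\le R^{1/2}\|f\|+C_lR^{-l}$ for every $l$. The weight with $\Xi(0)=0$ and $\Xi'=R^{-2}x\chi(x/R)^2$ is bounded independently of $R$, and (\ref{cont}) gives
\[
\frac d{dt}\int\Xi\rho\ge\frac h8\|f\|^2-\frac8R\|f\|\|\partial_xf\|\ge\frac h{16}\|f\|^2-C_lR^{-l}.
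\]
Consequently, for a large fixed $l$ and small $h$,
\[
\frac1T\int_0^T\cR\le C_lL\,e^{\Gamma_\infty L}R^{3/2}\big(T^{-1}+R^{-l}\big)\le R_1^{-2}.
\]
This argument applies on every interval $[t-T,t]$ with $t\ge T$, and after any recentering (\ref{sym}) with $\dot X=2hX$. Proposition \ref{iter} gives $\sup_jm_j(t)\le R_1^{-1/2}$. Since $|\psi|=|u|$ is bounded in $H^1$, the $L^\infty$ bound follows.
\end{proof}

\subsection{The lower bound}

We correct the energy by a virial term that accounts for the outgoing flux. A functional of this kind is used for the log-log law in \cite{MR}. Ours is built from a profile as in Section \ref{sec:proof}, but one whose support ends just before the turning point $\sqrt\mu$.

\begin{proof}[Proof of Theorem \ref{sharp}(i)]
By (\ref{sym}) we may take $\psi_0=\eta:=\eta_\mu$, so that $\psi$ is even.

\noindent{\it Step 1. The Lyapunov functional.} By Lemma \ref{prof}, choose a profile with $\{\gamma>0\}=[0,y_1)$, $y_1^2<\mu$ and $\Gamma_\infty>\pi\mu/2-\epsilon/2$. Let $R=e^{\Gamma_\infty L}$ and $\zeta_R=\zeta(x/R)$. For a small $\delta>0$, put $y_2=y_1+\delta$ and
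\[
\sigma_0(y)=\big(y^2-y_1^2\zeta(\delta y)\big)^{1/2},\qquad y\ge y_2 .
\]
We define an odd function $\sigma$ and even functions $G,P$, all vanishing at $0$. For $x\ge0$ and $y=hx$, let
\begin{gather*}
\sigma'=h(1-\zeta(x))^2g(y)\,e^{L(\Gamma(y)-\Gamma_\infty)},\qquad
\vartheta=\mathbf 1_{y\ge y_2}\big(1-h\delta(y_1/y)^{2+h}\big),\\
G'=4h\vartheta\sqrt{x\sigma\sigma'},\qquad P=G-\sigma^2-h^2x^2 .
\end{gather*}
Here $g>0$ is smooth, with $g,1/g,g',g''$ bounded uniformly in $h$. It equals $\sigma_0'$ on $[y_2,\infty)$, and is adjusted on $(y_1,y_2)$ so that $\sigma(x)=\sigma_0(hx)$ for $y\ge y_2$. This is possible because $\sigma(y_1L)\to0$ as $h\to0$. In particular, $\sigma=hx$ for $y\ge2/\delta$.

For $x\ge0$,
\[
P'=-2\big(h\sqrt x-\sqrt{\sigma\sigma'}\big)^2-4h(1-\vartheta)\sqrt{x\sigma\sigma'}\le0 .
\]
We have $P(y_2L)=-y_1^2-O(\delta)$. Since $\sigma_0\sigma_0'=y-\frac12y_1^2\delta\zeta'(\delta y)$, the two terms of $P'$ have integrals $O(\delta^2)$ and $O(\delta)$ over $[y_2L,\infty)$. As $y_1^2<\mu$, we can fix $\delta$ so that
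\begin{equation}\label{P}
\mu+P\ge c>0,\qquad|P|\le Ch^2x^2,\qquad|\sigma-hx|\le C .
\end{equation}
Let $v=\exp(-i\int_0^x\sigma)\psi$, which is even and bounded in $H^1$ by Lemma \ref{sob}. Define
\[
\cF(v)=\int\zeta_R\big(|\partial_xv|^2-\tfrac12|v|^4\big)+(\mu+P)|v|^2 .
\]

\noindent{\it Step 2. Almost monotonicity.} Let $\cF_0$ be the same functional without $\zeta_R$. Up to the conserved mass and energy, it equals $\int G\rho-2\sigma J$. Apply (\ref{cont})--(\ref{hardy}) with $a'=\sigma$ and $f=\sqrt{\sigma'}\,\psi$, and complete the square. The region $|x|\le2$ contributes at most $C/R$, so
\begin{equation}\label{F0}
\frac{d\cF_0}{dt}\le\frac CR+\int_{|x|\ge2}-4\Big|\partial_xf-\frac{iG'}{4\sigma'}f\Big|^2+(\rho-\Lambda)\sigma'\rho,
\end{equation}
where $\Lambda$ is even and, for $x\ge2$,
\[
\Lambda=(\log\sigma')''+4h^2x\frac\sigma{\sigma'}(1-\vartheta^2).
\]
We claim that $\Lambda\ge0$, and that $\Lambda\ge ch$ for $x\le2R$.

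For $y<y_2$ we have $\vartheta=0$ and $(\log\sigma')''=h\gamma'(y)+O(h^2)$. This suffices for $y\le y_0$, where $\gamma'\ge\gamma'(0)/2$. For $y_0\le y<y_2$, the proof of (\ref{w5}) gives $\sigma'\le(\gamma+o(1))\sigma$, and the claim follows from (\ref{profile}). For $y\ge y_2$, the second term of $\Lambda$ is at least $cy^2(1-\vartheta)\ge c'hy^{-h}$. The first term is $O(h^2)$, and vanishes for $y\ge2/\delta$. Since $R^h=e^{\Gamma_\infty}$, the claim is proved.

On $|x|\ge R$, the density multiplied by $\zeta_R$ in $\cF$ is $e=|\partial_xu|^2-\frac12\rho^2$. By (\ref{ueq}),
\[
\partial_te+\partial_x(2hxe+\mathcal J)=-4h|\partial_xu|^2+h\rho^2,
\]
where the energy current $\mathcal J$ of the cubic equation is bounded in $L^1$ by Lemma \ref{sob}. Since $x\zeta_R'\le0$,
\begin{equation}\label{Fcut}
\frac d{dt}(\cF-\cF_0)\le\int(1-\zeta_R)\big(4h|\partial_xu|^2-h\rho^2\big)+Ch\int_{R\le|x|\le2R}\rho^2+\frac CR .
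\end{equation}
On $|x|\ge R$ we have $\sigma'=h$, and the negative square in (\ref{F0}) equals $-4h|\partial_xu+O(R^{-1})u|^2$. Adding (\ref{F0}) and (\ref{Fcut}), we find
\begin{equation}\label{mono}
\frac{d\cF}{dt}\le\frac CR+\int_{2\le|x|\le2R}(C\rho-ch)\,\sigma'\rho .
\end{equation}

\noindent{\it Step 3. Control of the fluctuation.} Write $v=e^{i\varphi}(\eta+w)$, with $\varphi$ minimizing $\|w\|$. Then $\int\eta\Im w=0$, and conservation of mass gives $2\int\eta\Re w=-\|w\|^2$. The function $\sigma$ is exponentially small on $|x|\le y_1L/2$. Hence $\|w(0)\|$ and $\cF(v(0))-\cF(\eta)$ are $O(e^{-cL})$.

Consider an interval $[0,t_1]$ with $t_1\le e^{(\pi\mu/2-\epsilon)L}$, on which $\|w\|\le h^{3/2}$. There $\|w\|_{L^\infty}^2\le Ch^{3/2}$, by the $H^1$ bound. So the integrand in (\ref{mono}) is nonpositive for $|x|\ge C\log L$. On $|x|\le C\log L$ we have $\sigma'\le L^{C'}/R$. Integrating in time and using $\Gamma_\infty>\pi\mu/2-\epsilon/2$, we obtain
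\begin{equation}\label{up}
\cF(v(t))-\cF(\eta)\le Ce^{-cL},\qquad0\le t\le t_1 .
\end{equation}
Now expand $\cF(\eta+w)-\cF(\eta)$. The linear term is $O(h^2\|w\|)$, by (\ref{P}) and the equation for $\eta$. The cubic and quartic terms are $O(\|w\|_{L^\infty}\|w\|^2)$. For the quadratic term we use Weinstein's estimate \cite{We}: for even $f\in H^1$,
\[
\int|\partial_xf|^2+\mu|f|^2-\eta^2\big(3(\Re f)^2+(\Im f)^2\big)\ge c\|f\|_{H^1}^2-C\Big|\int\eta f\Big|^2 .
\]
Take an even partition of unity $\chi_1^2+\chi_2^2=1$ on the scale $L^{1/2}$, with $\chi_1=1$ on $|x|\le L^{1/2}$ and $\chi_1=0$ on $|x|\ge2L^{1/2}$. The localization error is $O(h)\|w\|^2$. On the support of $\chi_1$ we have $P=O(h)$, and we apply Weinstein's estimate to $\chi_1w$. On the support of $\chi_2$, $\eta$ is negligible and $\mu+P\ge c$. Altogether,
\[
\cF(v)-\cF(\eta)\ge c\|w\|^2-Ch^2\|w\| .
\]
With (\ref{up}) this gives $\|w\|\le Ch^2$, which improves the assumed bound. By continuity, it holds up to time $e^{(\pi\mu/2-\epsilon)L}$. Finally $\|(e^{i\int_0^x\sigma}-1)\eta\|=O(e^{-cL})$, so $\|\psi-e^{i\varphi}\eta\|\le Ch^2$.
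\end{proof}

\section{Appendix}

\noindent{\bf A Liouville theorem for the cubic equation.} The soliton $e^{i\mu t}\eta_\mu$ satisfies the decay hypothesis below with $2\kappa=\|\eta_\mu\|^2$, so the condition on the mass is sharp.

\begin{lemma}\label{liouville}
Let $u$ solve $i\partial_tu+\partial_x^2u+|u|^2u=0$ on $\bbR\times\bbR$, with $u\in L^\infty(\bbR,H^l)$ for every $l$. Suppose that
\[
\int_x^{x+1}|u(t)|^2\le Ce^{-\kappa x}\qquad\text{for all }x\ge0,\ t\in\bbR .
\]
If $\|u\|^2<2\kappa$, then $u=0$.
\end{lemma}

\begin{proof}
Let $q=u/\sqrt2$, and choose $\|q\|^2/4<\beta'<\beta<\kappa/4$. By interpolation, $q$ and its derivatives are $O(e^{-2\beta x})$ for $x\ge0$, uniformly in $t$. The equation is the compatibility condition for the Zakharov--Shabat system \cite{ZS}
\[
\partial_x\Phi=\begin{pmatrix}-i\xi&q\\-\overline q&i\xi\end{pmatrix}\Phi,\qquad
\partial_t\Phi=\mathsf B\Phi,\qquad
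\mathsf B=\begin{pmatrix}-2i\xi^2+i|q|^2&2\xi q+i\partial_xq\\-2\xi\overline q+i\partial_x\overline q&2i\xi^2-i|q|^2\end{pmatrix}.
\]
With $\Phi=e^{-i\xi x-2i\xi^2t}n$, the first equation reads
\begin{equation}\label{ZS}
n_1'=qn_2,\qquad n_2'=2i\xi n_2-\overline qn_1 .
\end{equation}
The determinant of any two solutions of (\ref{ZS}) is a constant multiple of $e^{2i\xi x}$. Define solutions $n^\pm$ by the Volterra equations
\[
n_1^\pm(x)=1+\int_{\pm\infty}^xqn_2^\pm\,dy,\qquad n_2^\pm(x)=-\int_{\pm\infty}^xe^{2i\xi(x-y)}\overline qn_1^\pm\,dy .
\]
The solution $n^-$ is analytic in $\Im\xi>0$, and iteration gives $|n_1^-|\le\exp(\|q\|^2/(2\Im\xi))$. By the exponential decay, $n^+$ is analytic in $\Im\xi<\beta$, and $n^+=(1,0)+O(e^{-2\beta x})$ as $x\to+\infty$. For fixed $x$, both are bounded uniformly in $t$ on every closed half-plane contained in their domains.

Let $A(\xi)=n_1^-(+\infty)$. For Schwartz $q$, two facts are classical \cite{FT}. First, $A\to1$ as $|\xi|\to\infty$ in $\Im\xi\ge\beta'$. Second, by the trace formula for $\|q\|^2$, every zero of $A$ in the upper half-plane satisfies $4\Im\xi\le\|q\|^2$. Both facts extend to $q\in L^2$, the second by Hurwitz's theorem, because $A$ depends continuously on $q\in L^2$, uniformly on half-planes $\Im\xi\ge c>0$. Thus $1/A$ is bounded on $\Im\xi\ge\beta'$.

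Let $0<\Im\xi<\beta$. By compatibility, $r^\pm=\partial_tn^\pm-(\mathsf B+2i\xi^2)n^\pm$ solves (\ref{ZS}). The Volterra equations and their time derivatives show that $r^-\to0$ at $-\infty$ and $r^+=O(e^{-2\beta x})$ at $+\infty$. Comparison with $e^{2i\xi x}$ forces $\det(r^\pm,n^\pm)=0$. So $r^\pm$ is a constant multiple of $n^\pm$, and the limits at $\pm\infty$ give $r^\pm=0$.

Since $\mathsf B$ is traceless, $e^{-4i\xi^2t}\det(n^-,n^+)|_{x=0}$ is therefore independent of $t$. The determinant is bounded in $t$, while $|e^{-4i\xi^2t}|=e^{8t\Re\xi\,\Im\xi}$. It follows that the determinant vanishes when $\Re\xi\ne0$, and hence throughout the strip. Thus $n^-=An^+$ there.

For fixed $(t,x)$, the functions $n^+$ and $n^-/A$ now fit together into a bounded entire function of $\xi$. So $n^+$ does not depend on $\xi$. Then (\ref{ZS}) forces $n_2^+=0$, hence $n_1^+=1$ and $q=0$.
\end{proof}

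\end{document}
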